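\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\geq{\geqslant}
\def\leq{\leqslant}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\eps{\varepsilon}
\def\cQ{\mathcal{Q}}
\def\cG{\mathcal{G}}

\title{Multiple mixing for Arnol'd and Kochergin flows by counting scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Fayad and Kanigowski that Arnol'd flows and Kochergin flows are mixing of all orders, for sets of rotation numbers of full measure and of full Hausdorff dimension respectively.

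The proof uses no Ratner property. An entropy count shows that it is enough to control the shear of nearby orbits in measure, at a single time for each scale, and for just over half of the dyadic scales. The passage from mixing to multiple mixing then works for every irrational rotation and every position of the singularities.
\end{abstract}

\section{Introduction}

Rokhlin \cite{Ro} asked whether a mixing system must be mixing of all orders. For a long time the answer was known only class by class, for instance for horocycle flows \cite{Ma} and for systems with singular spectrum \cite{Ho}. The area preserving surface flows of Arnol'd and Kochergin were a prominent test case. They are special flows over a circle rotation $x\mapsto x+\alpha$, under a ceiling function whose singularities are asymmetric logarithmic for the former and of power type for the latter. Their mixing goes back to Kochergin \cite{Ko75,Ko03,Ko04} and to Sinai and Khanin \cite{SK}. The following theorem, stated here informally, is due to Fayad and Kanigowski \cite{FK}.

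\medskip
\noindent{\bf Theorem.} {\it Mixing of all orders holds for Arnol'd flows when $\alpha$ lies in a set of full Lebesgue measure, and for Kochergin flows when $\alpha$ lies in a set of full Hausdorff dimension.}
\medskip

We know of three routes to results of this kind. The original one, carried to higher genus in \cite{KKU}, builds on \cite{Ra,FL}. It establishes a switchable form of Ratner's property, deduces that non-product ergodic joinings are finite extensions, and concludes by a theorem of Ryzhikov and Thouvenot \cite{RT}. Kanigowski and Ravotti \cite{KR} work directly with correlations, through an induction on local decay estimates in towers. They cover, among other flows, Kochergin flows with one symmetric singularity over any irrational rotation. Finally, a recent preprint \cite{OA} answers Rokhlin's question in general, by means of saturated extensions of arrays of joinings and an analysis of the associated operators. We use none of these results.

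To explain the simplification, recall Ratner's mechanism \cite{Ra}. If two nearby generic points of a joining drift apart along the flow by a definite bounded amount, the joining acquires an extra invariance, and this makes it a product. In the usual argument the joining dictates the distance between the two points. One must therefore control the drift of \emph{all} close pairs in a fixed large set, at \emph{all} scales, over long windows of time. This is the source of the delicate estimates in \cite{FK}, and of the hypotheses made there on $\alpha$ and on the singularities.

We let entropy choose the scale instead. Take a non-product joining of three pairwise independent copies of the flow, condition on the first copy, and read the binary digits of the base coordinates of the other two. If the flow shears most points at scale $2^{-m}$, Ratner's mechanism shows that the next pair of digits is nearly determined by the preceding ones. At any other scale this pair carries at most two bits. But pairwise independence requires one bit per scale on average. So the shearing scales cannot have density above $1/2$. The exceptional set may now change from one scale to the next, and the required estimates on Birkhoff sums come down to Markov's inequality, convexity and the Denjoy--Koksma inequality.

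Several ingredients are borrowed. Lemma \ref{gap} is Ratner's idea, in the compactness form familiar from homogeneous dynamics (see for example \cite{Li}). Summing entropies over dyadic scales is standard in fractal geometry \cite{HS}, and a different entropy count for pairwise independent joinings appears in \cite{JR}. The use of convexity and of the Denjoy--Koksma inequality follows \cite{Ko75,SK}. What we have not found in the literature is the criterion obtained by combining them, Theorem \ref{crit} below.

\medskip
We now state the results. Let $\T=\R/\Z$ carry the Lebesgue measure $\lambda$. Let $\alpha$ be irrational with continued fraction denominators $(q_s)$, so that $\|q_s\alpha\|<1/q_{s+1}$.

\begin{definition}\label{type}{\em
Let $1\leq\beta<2$. A positive function $f\in C^1(\T\setminus\{a_1,\dots,a_k\})$ has {\em singularities of order $\beta$} if there are $A_i,B_i\geq0$ with
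\[
\lim_{x\to0^+}x^\beta f'(a_i+x)=-A_i,\qquad \lim_{x\to0^+}x^\beta f'(a_i-x)=B_i\qquad(1\leq i\leq k).
\]
We consider two cases:
\[
\text{(A)}\quad \beta=1\ \text{ and }\ \sum A_i\neq\sum B_i;\qquad\qquad
\text{(K)}\quad \beta>1\ \text{ and }\ \sum(A_i+B_i)>0 .
\]}
\end{definition}

Such an $f$ is integrable. Rescaling time, we assume $\int f\,d\lambda=1$. We write $(T_t)$ for the special flow over the rotation by $\alpha$ and under $f$. A flow has the {\em PID property} \cite{JuR} if each of its self-joinings with pairwise independent coordinates is the product measure.

\begin{theorem}\label{main}
Let $\alpha$ be any irrational number and let $f$ be as in {\rm(A)} or {\rm(K)}. If $(T_t)$ is weakly mixing, it has the PID property. If it is mixing, it is mixing of all orders.
\end{theorem}

In \cite{FK} two-fold mixing is quoted from Kochergin. Since Definition \ref{type}, like the corresponding definition in \cite{FK}, controls only one derivative of $f$, we include a proof of it for the rotation numbers needed in the Theorem. Recall that $\alpha$ is of {\em Roth type} if $\log q_{s+1}/\log q_s\to1$, and of {\em bounded type} if $q_{s+1}/q_s$ is bounded. The first class has full measure and the second has full Hausdorff dimension.

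\begin{proposition}\label{mix}
The flow $(T_t)$ is mixing in case {\rm(A)} if $\alpha$ is of Roth type, and in case {\rm(K)} if $\alpha$ is of bounded type.
\end{proposition}

The next two corollaries follow at once, and together they give the Theorem.

\subsection{Logarithmic singularities}

\begin{corollary}\label{log}
In case {\rm(A)}, $(T_t)$ is mixing of all orders for every $\alpha$ of Roth type. For any other irrational $\alpha$, it is mixing of all orders whenever it is mixing.
\end{corollary}

Corollary 1.6 of \cite{FK} concerns the ceiling functions of case (A). It assumes that $\alpha$ lies in a certain set of full measure and that the $a_i$ are badly approximable by $\alpha$. It takes mixing from \cite{Ko03} and deduces multiple mixing. Theorem \ref{main} makes this deduction without either assumption, so it yields the same conclusion from the same input. On the null set of $\alpha$ that are not of Roth type we do not reprove that input. It is supplied, for instance, by \cite{Ko04} for the strongly asymmetric ceiling functions studied there.

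\subsection{Power singularities}

\begin{corollary}\label{pow}
In case {\rm(K)}, $(T_t)$ is mixing of all orders for every $\alpha$ of bounded type. For any other irrational $\alpha$, it is mixing of all orders whenever it is mixing.
\end{corollary}

If $f$ has one-sided singularities of types $x^{\gamma_i}$ and $x^{\delta_i}$ with exponents in $(-1,0)$, we are in case (K) with $\beta=1-\min_i\{\gamma_i,\delta_i\}$. The weaker singularities simply have coefficient zero. So Corollary \ref{pow} contains the multiple mixing statement of \cite[Corollary 1.8]{FK}, with no condition on the positions of the singularities.

The switchable Ratner property, which is the tool of \cite{FK} and is also recorded in those two corollaries, is neither used nor proved here.

\subsection{Plan of the paper}

Section \ref{sec.join} defines shearing scales and proves the criterion for the PID property. Section \ref{sec.est} estimates Birkhoff sums and derives Theorem \ref{main}. The Appendix obtains Proposition \ref{mix} from the same estimate. Apart from textbook facts on ergodic theorems, joinings and Shannon entropy \cite{Gl}, the only result we quote in the proofs is the Denjoy--Koksma inequality \eqref{DK}.

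\section{Shearing scales and joinings}\label{sec.join}

In this section $f$ is any positive function of integral one that is continuous outside a finite set. For a function $\phi$ on $\T$ we write $\phi^{(n)}(x)=\sum_{0\leq j<n}\phi(x+j\alpha)$.

Let $\T_0$ be the set of points whose orbit avoids the singularities of $f$. The phase space $X$ is the quotient of $\T_0\times\R$ by $(x,u+f(x))\sim(x+\alpha,u)$. We write $[x,u]$ for the class of $(x,u)$, and $T_t[x,u]=[x,u+t]$. As $f^{(n)}\to\infty$ uniformly, the identification is proper. Hence $X$ is separable and metrizable in the quotient topology, and the flow is continuous.

As a measure space, $X$ is the region $D=\{(x,u)\in\T_0\times\R:0\leq u<f(x)\}$ with $d\mu=dx\,du$. The notation $z=(x,u)$ always refers to these coordinates. Compact subsets of $D$ are understood in the topology of $\T\times\R$. We identify a set $E\subset\T$ with the part of $X$ above it, so that $\mu(E)=\int_Ef\,d\lambda$ is small when $\lambda(E)$ is small.

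For $z=(x,u)$ and $t>0$, let $n=n(z,t)$ be defined by $f^{(n)}(x)\leq u+t<f^{(n+1)}(x)$. The {\em shear} is
\[
\Delta_t(z,\delta)=f^{(n)}(x+\delta)-f^{(n)}(x).
\]
If $T_tz=(y,v)$, then $y=x+n\alpha$ and $v=u+t-f^{(n)}(x)$. Therefore, whenever $x+\delta\in\T_0$,
\begin{equation}\label{shear}
T_t[x+\delta,\,u+p]=[y+\delta,\;v+p-\Delta_t(z,\delta)]\qquad(p\in\R).
\end{equation}

\begin{definition}\label{scales}{\em
A set $S\subset\N$ is a {\em set of shearing scales} if for every $\eps>0$ there is $K\geq1$ with the following property. For each large $m\in S$ there are a time $t>0$ and a set $Z\subset X$ with $\mu(Z)>1-\eps$ such that
\begin{equation}\label{bilip}
K^{-1}2^m|\delta|\leq|\Delta_t(z,\delta)|\leq K2^m|\delta|\qquad\text{for } z\in Z,\ |\delta|\leq2^{-m}.
\end{equation}}
\end{definition}

Both $t$ and $Z$ may depend on $m$.

\begin{theorem}\label{crit}
If $(T_t)$ is weakly mixing and has a set of shearing scales of upper density greater than $1/2$, then it has the PID property. If it is moreover mixing, it is mixing of all orders.
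\end{theorem}

Assume that $(T_t)$ is weakly mixing and fix $d\geq2$. Call a self-joining $\nu$ on $X^{d+1}$ {\em exceptional} if it is ergodic, any $d$ of the coordinates $z_0,\dots,z_d$ are independent, and $\nu\neq\mu^{d+1}$. A point is {\em generic} if the empirical measures along its forward orbit converge weakly to $\nu$. Almost every point is generic. On $\R^{d+1}$ we use the maximum norm.

\begin{lemma}\label{gap}
Let $\nu$ be exceptional, let $C\subset D^{d+1}$ be a compact set of generic points, and let $0<c<c'$. There is $r>0$ such that the following holds. Suppose that $\mathbf z,\mathbf z'\in C$ satisfy
\[
z_i=(x_i,u_i),\qquad z_i'=[x_i+\delta_i,\,u_i+p_i]\qquad(0\leq i\leq d)
\]
with $|\delta|\leq r$, $|p|\leq c'$ and $p_0=0$. Then $|p|<c$.
\end{lemma}

\begin{proof}
Otherwise, letting $r\to0$ and passing to a limit, we find $\mathbf z\in C$ and $p\neq0$ with $p_0=0$ such that $\Phi\mathbf z\in C$, where $\Phi=T_{p_0}\times\dots\times T_{p_d}$. The homeomorphism $\Phi$ commutes with the diagonal flow. So $\Phi\mathbf z$ is generic for $\Phi_*\nu$ as well as for $\nu$, and $\Phi_*\nu=\nu$.

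Let $I=\{i:p_i\neq0\}$ and $J=\{i:p_i=0\}$. Each has at most $d$ elements, so the corresponding marginals of $\nu$ are $\mu^I$ and $\mu^J$. The map $\Phi$ is the identity on $X^J$, and by weak mixing it is ergodic on $(X^I,\mu^I)$. For bounded $F$ on $X^I$ and $G$ on $X^J$, the mean ergodic theorem gives
\[
\int FG\,d\nu=\int\Big(\frac1n\sum_{j<n}F\circ\Phi^j\Big)G\,d\nu\longrightarrow\int F\,d\mu^I\int G\,d\mu^J .
\]
Thus $\nu=\mu^{d+1}$, a contradiction.
\end{proof}

Let $\cQ_m$ be the partition of $X^{d+1}$ according to the dyadic arcs of length $2^{-m}$ that contain $x_1,\dots,x_d$. Each of its atoms splits into $2^d$ atoms of $\cQ_{m+1}$. Measuring entropy in bits, we set
\[
h_m=H_\nu(\cQ_{m+1}\mid\cQ_m,z_0)\in[0,d].
\]

\begin{lemma}\label{digit}
If $\nu$ is exceptional and $S$ is a set of shearing scales, then $h_m\to0$ as $m\to\infty$ in $S$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$ and let $K$ be as in Definition \ref{scales}. Choose a compact set $C\subset D^{d+1}$ of generic points with $\nu(C)>1-\eps$, and let $U$ bound the heights $u_i$ on $C$. For large $m\in S$, take $t$ and $Z$ from Definition \ref{scales}. Let $G$ be the set of $\mathbf z$ such that
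\begin{itemize}
\item $\mathbf z\in C$ and $T_t\mathbf z\in C$;
\item for $1\leq i\leq d$, we have $z_i\in Z$ and $x_i$ is at distance at least $\eps2^{-m}$ from $2^{-m-1}\Z$.
\end{itemize}
The $\eps2^{-m}$-neighbourhood of $2^{-m-1}\Z$ is periodic and has Lebesgue measure $4\eps$. As $f\in L^1$, its $\mu$-measure tends to $4\eps$. Hence $\nu(G^c)\leq2\eps+d\eps+5d\eps\leq7d\eps$ for large $m$.

Let $\mathbf z,\mathbf z'\in G$ have $z_0=z_0'$ and lie in the same atom of $\cQ_m$. We claim that, if $m$ is large, they lie in the same atom of $\cQ_{m+1}$. Put
\[
\delta_i=x_i'-x_i,\qquad p_i=u_i'-u_i,\qquad\Delta_i=\Delta_t(z_i,\delta_i).
\]
Then $\delta_0=p_0=\Delta_0=0$, $|\delta|\leq2^{-m}$, $|p|\leq U$, and $|\Delta|\leq K$ by \eqref{bilip}. Apply Lemma \ref{gap} with $c=\eps/(2K)$ and $c'=U+K$. For the pair $\mathbf z,\mathbf z'$ it gives $|p|<c$. For the pair $T_t\mathbf z,T_t\mathbf z'$ it gives $|p-\Delta|<c$, in view of \eqref{shear}. So $|\Delta|<\eps/K$, and the lower bound in \eqref{bilip} yields $|\delta|<\eps2^{-m}$. No point of $2^{-m-1}\Z$ can then separate $x_i$ from $x_i'$, which proves the claim.

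Let $\cG=\{G,G^c\}$. By the claim, on $G$ the atom of $\cQ_{m+1}$ is determined by $z_0$ and the atom of $\cQ_m$. On $G^c$ there are at most $2^d$ choices for it. Therefore
\[
h_m\leq H_\nu(\cG)+H_\nu(\cQ_{m+1}\mid\cQ_m,z_0,\cG)\leq H_\nu(\cG)+d\,\nu(G^c).
\]
Since $\nu(G^c)\leq7d\eps$, the right-hand side is as small as we please.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Suppose that $\nu$ is exceptional. By the chain rule, Lemma \ref{digit} and the density assumption,
\[
\liminf_{M\to\infty}\frac1MH_\nu(\cQ_M\mid z_0)=\liminf_{M\to\infty}\frac1M\sum_{m<M}h_m<\frac d2 .
\]
On the other hand, let $\mathcal I_M$ be the partition of $X$ by dyadic arcs of length $2^{-M}$ in the base. The atom containing $(x,u)$ has measure $(f(x)+o(1))2^{-M}$. So $H_\mu(\mathcal I_M)\geq M-o(M)$ by Fatou's lemma. As $z_0,\dots,z_{d-1}$ are independent,
\[
H_\nu(\cQ_M\mid z_0)\geq(d-1)H_\mu(\mathcal I_M)\geq(d-1)(M-o(M)).
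\]
Since $d-1\geq d/2$, this is a contradiction. Hence there are no exceptional joinings.

Now let $\nu$ be any self-joining on $X^{d+1}$ in which any $d$ coordinates are independent. As $\mu^d$ is ergodic, almost every ergodic component of $\nu$ has the same property. These components are not exceptional, so $\nu=\mu^{d+1}$. Induction on $d$ gives the PID property.

Finally, assume mixing and let $t_0<\dots<t_d$ vary so that all gaps tend to infinity. The images of $\mu$ under $z\mapsto(T_{t_0}z,\dots,T_{t_d}z)$ lie in the space of self-joinings, which is compact for convergence on measurable rectangles. Every limit point is pairwise independent, hence equal to $\mu^{d+1}$. This is mixing of all orders.
\end{proof}

\section{Shearing scales for ceiling functions with singularities}\label{sec.est}

From now on $f$ is as in (A) or (K). Let $\sigma(x)=\min_i\|x-a_i\|$, and let $\{\cdot\}$ denote the fractional part. We compare $f'$ with
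\[
g(x)=\sum_{i=1}^k\Big(B_i\{a_i-x\}^{-\beta}-A_i\{x-a_i\}^{-\beta}\Big).
\]
This function satisfies
\begin{equation}\label{model}
g=O(\sigma^{-\beta}),\qquad 0<g'=O(\sigma^{-\beta-1}),\qquad f'-g=o(\sigma^{-\beta})\ \text{ as }\sigma\to0 .
\end{equation}
Put $V(q)=\log q$ in case (A) and $V(q)=q^{\beta-1}$ in case (K).

Fix $\eta\in(0,1)$. We consider sequences of quadruples $(t,N,q,\rho)$, where $N\in\N$ and $q$ is a denominator of $\alpha$. The index is omitted, and limits are taken along the sequence. Such a sequence is {\em admissible} if
\[
q\to\infty,\qquad q\leq N,\qquad N/t\to1,\qquad \eta/N\leq\rho\leq1/q,
\]
and in addition
\[
\text{in case (A): }\ q\mid N\ \text{ and }\ \log(1/\rho)\sim\log q;\qquad\quad\text{in case (K): }\ \rho=\eta/q .
\]
For Theorem \ref{main} only $t=N$ and $\rho=\eta/q$ are needed. The extra freedom serves in the Appendix. We set
\[
L=NV(q),\qquad E=\{x\in\T:\sigma(x+j\alpha)\geq\rho\ \text{ for }0\leq j<2N\}.
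\]

\begin{proposition}\label{drift}
Along an admissible sequence the following hold.

\smallskip\noindent{\bf Part a.} For every $\eps>0$ there is $K\geq1$ such that, eventually,
\[
L/K\leq|g^{(N)}(x)|\leq KL
\]
for all $x\in E$ outside a set of $\mu$-measure less than $\eps$.

\smallskip\noindent{\bf Part b.} For every $R>0$ there are sets $Y\subset X$ with $\mu(Y)\to1$ such that
\[
\Delta_t(z,\delta)=\delta\big(g^{(N)}(x)+o(L)\big)
\]
uniformly for $z=(x,u)\in Y$ with $x\in E$, and for $|\delta|\leq R/L$.
\end{proposition}

We first deduce the main theorem from this proposition.

\subsection{Proof of Theorem \ref{main}}

For large $s$, consider the intervals
\[
J_s=\big[\log_2(q_sV(q_s)),\ \log_2(q_{s+1}V(q_s))\big].
\]
They are disjoint, and $J_s$ has length $\log_2(q_{s+1}/q_s)$. Let $S$ be the set of integer parts of the points of $\bigcup_sJ_s$. The left endpoint of $J_s$ is $(\beta+o(1))\log_2q_s$, and the intervals preceding it have total length $\log_2q_s-O(1)$. So $S$ has upper density at least $1/\beta>1/2$. By Theorem \ref{crit}, it remains to check that $S$ is a set of shearing scales.

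Given $m\in S$, choose $s$ such that $q=q_s$ satisfies $\frac12qV(q)\leq2^m\leq q_{s+1}V(q)$. Put
\[
b=\Big\lceil\frac{\eta\,2^m}{qV(q)}\Big\rceil,\qquad t=N=bq,\qquad\rho=\eta/q .
\]
As $m\to\infty$ in $S$, this is an admissible sequence, and
\[
\eta2^m\leq L\leq3\cdot2^m,\qquad b-1\leq\eta\,q_{s+1}/q .
\]
Every $0\leq j<2N$ can be written as $lq+j'$ with $0\leq j'<2q$ and $0\leq l\leq2(b-1)$. Here $\|lq\alpha\|\leq l/q_{s+1}\leq2\eta/q$. Hence $x\in E$ as soon as $\sigma(x+j'\alpha)\geq3\eta/q$ for all $0\leq j'<2q$. It follows that $\lambda(E^c)\leq12k\eta$.

Given $\eps$, fix $\eta$ so small that this forces $\mu(E^c)<\eps/3$. Apply Part a with $\eps/3$ and Part b with $R=3$, noting that $2^{-m}\leq3/L$. For large $m\in S$ we obtain a set of measure greater than $1-\eps$ on which
\[
\frac{\eta}{2K}\,2^m|\delta|\leq|\Delta_t(z,\delta)|\leq6K\,2^m|\delta|\qquad\text{for }|\delta|\leq2^{-m}.
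\]
This is \eqref{bilip}, with the constant $6K/\eta$. \hfill$\square$

\subsection{Proof of Proposition \ref{drift}, Part a}

Write $\phi_\rho$ for the function equal to $\phi$ on $\{\sigma\geq\rho\}$ and to zero elsewhere. In both cases admissibility gives
\begin{equation}\label{int}
\int(\sigma^{-\beta})_\rho\,d\lambda=O(V(q)),
\end{equation}
with a constant that may depend on $\eta$. On $E$ we have $g^{(N)}=g_\rho^{(N)}$. It suffices to bound the Lebesgue measure of the exceptional set.

\medskip\noindent{\bf Case (A).} The Denjoy--Koksma inequality \cite{He} states that
\begin{equation}\label{DK}
\Big|\phi^{(q)}(x)-q\int\phi\,d\lambda\Big|\leq\operatorname{Var}\phi
\end{equation}
for every $\phi$ of bounded variation, every $x$ and every denominator $q$. Let $\tau=\sum B_i-\sum A_i\neq0$. The function $g_{1/q}$ has integral $\tau\log q+O(1)$ and variation $O(q)$. Applying \eqref{DK} to $N/q$ consecutive blocks, we get $g_{1/q}^{(N)}=\tau L+O(N)$. Moreover
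\[
\|g_\rho-g_{1/q}\|_{L^1}=O\Big(\log\frac1{q\rho}\Big)=o(\log q).
\]
So $g_\rho^{(N)}/L\to\tau$ in $L^1(\lambda)$, which gives both bounds.

\medskip\noindent{\bf Case (K).} By \eqref{model} and \eqref{int}, $\|g_\rho^{(N)}\|_{L^1}=O(L)$. The upper bound follows from Markov's inequality.

For the lower bound, suppose that $A_i>0$ for some $i$; the case $B_i>0$ is symmetric. Any $q$ consecutive points of an orbit meet the arc $(a_i,a_i+2/q)$, on which $g'\geq A_i(q/2)^{\beta+1}$. Since $g'>0$ everywhere, on $E$ we have
\[
\big(g^{(N)}\big)'\geq\lfloor N/q\rfloor A_i(q/2)^{\beta+1}\geq c\,qL
\]
with a constant $c>0$. The complement of $E$ is a union of arcs of length $2\rho$, so $E$ has at most $1/(2\rho)=q/(2\eta)$ components. On each of them, the set where $|g^{(N)}|<L/K$ has length at most $2/(cqK)$. The total length is at most $1/(c\eta K)$, which is small for large $K$. \hfill$\square$

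\subsection{Proof of Proposition \ref{drift}, Part b}

By Birkhoff's theorem, $n(z,t)/t\to1$ almost everywhere. So there are numbers $\theta\to0$ such that $n=n(z,t)$ satisfies $|n-N|\leq\theta N$ outside a set of measure $o(1)$.

Since $L\rho\geq\eta V(q)\to\infty$, we have $R/L=o(\rho)$. Define
\[
\psi(x)=\sup_{|y-x|\leq R/L}|f'(y)-g(x)|\quad\text{if }\sigma(x)\geq\rho,\qquad\psi(x)=0\quad\text{otherwise.}
\]
For such $x$ and $y$ we have $\sigma(y)\sim\sigma(x)$, and \eqref{model} gives
\[
|g(y)-g(x)|=O\big((R/L)\,\sigma(x)^{-\beta-1}\big)=o(1)\,\sigma(x)^{-\beta}.
\]
Together with the last part of \eqref{model}, this shows that for every $\kappa>0$ there is $C_\kappa$ such that eventually $\psi\leq\kappa(\sigma^{-\beta})_\rho+C_\kappa$. By \eqref{int}, $\int\psi\,d\lambda=o(V(q))$.

Let $x\in E$ and $|n-N|\leq\theta N$. Then $f^{(n)}$ is $C^1$ on the arc $|y-x|\leq R/L$, and on that arc
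\[
\big|(f^{(n)})'(y)-g^{(N)}(x)\big|\leq\psi^{(2N)}(x)+\sum_{|j-N|\leq\theta N}|g_\rho(x+j\alpha)| .
\]
The right-hand side depends only on $x$, and its integral over $\T$ is $o(NV(q))=o(L)$. By Markov's inequality it is $o(L)$ outside a set of measure $o(1)$. Let $Y$ be the complement of the two exceptional sets. The mean value theorem completes the proof. \hfill$\square$

\appendix
\section{Proof of Proposition \ref{mix}}

This is the classical argument of mixing by shear \cite{Ko75,Ma,SK}. Any sequence $t\to\infty$ can be completed to an admissible one.
\begin{itemize}
\item In case (K), take $N=\lfloor t\rfloor$, the largest denominator $q\leq N$, and $\rho=\eta/q$. Bounded type gives $N=O(q)$.
\item In case (A), take the largest denominator $q\leq t/\log t$, then $N=q\lfloor t/q\rfloor$ and $\rho=\eta/N$. Roth type gives $\log q\sim\log t$.
\end{itemize}
In both cases $\lambda(E^c)\leq4kN\rho=O(\eta)$.

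Let $F$ be continuous on $X$ with zero mean. Let $F_0$ be continuous on $\T\times\R$, with compact support in $\{\sigma(x)>0,\ 0<u<f(x)\}$. Assume $|F|,|F_0|\leq1$. By density it is enough to show that $\int F_0\cdot F\circ T_t\,d\mu\to0$.

Given $\eps>0$, fix $\eta$ so that $\mu(E^c)<\eps$, and take $K$ from Part a of Proposition \ref{drift}. The flow is ergodic. By the theorems of Birkhoff and Egorov, there are $R>0$ and a compact set $C\subset D$ with $\mu(C)>1-\eps$ such that
\begin{equation}\label{avg}
\Big|\frac1\ell\int_0^\ell F(T_\xi w)\,d\xi\Big|<\eps\qquad\text{for }w\in C,\ |\ell|\geq R/K .
\end{equation}
Put $r=R/L$, so that $r\to0$. Replace $x$ by $x+\delta$, use the uniform continuity of $F_0$, and average over $\delta\in[0,r]$. This gives
\[
\int F_0\cdot F\circ T_t\,d\mu=\int_DF_0(x,u)\Big(\frac1r\int_0^rF\big(T_t[x+\delta,u]\big)\,d\delta\Big)\,d\mu+o(1).
\]

For large $t$, and outside a set of measure $4\eps$, the point $z=(x,u)$ satisfies the conclusions of both parts of Proposition \ref{drift}, and $w=T_tz=(y,v)$ lies in $C$. For such $z$, \eqref{shear} gives
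\[
T_t[x+\delta,u]=\big[y+\delta,\ v-\delta g^{(N)}(x)+o(1)\big],\qquad|\delta g^{(N)}(x)|\leq RK .
\]
Since $F$ is continuous and $C$ is compact, the value of $F$ at this point is $F(T_{-\delta g^{(N)}(x)}w)+o(1)$, uniformly in $z$ and $\delta$. Up to $o(1)$, the inner average is therefore the average in \eqref{avg} with $\ell=-r\,g^{(N)}(x)$, and $|\ell|\geq R/K$. Hence
\[
\limsup\Big|\int F_0\cdot F\circ T_t\,d\mu\Big|\leq5\eps .
\]
As $\eps$ is arbitrary, the flow is mixing. \hfill$\square$

\end{document}
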